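\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noadjust]{cite}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{construction}{Construction}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Rk}{Rk}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{Explicit Quartic Extractors for Sumset Sources of Sublinear Entropy via Inner Products over Growing Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Randomness extractors are studied whose output bits are polynomials of fixed degree over $\F_2$. An explicit extractor of degree four is obtained for the sum of two independent $n$-bit sources, each of min-entropy $n/(\log n)^c$, where $c>0$ is an absolute constant. For any $\alpha<1/2$, it outputs $\lfloor n^\alpha\rfloor$ bits with error $2^{-\Omega(n^\alpha)}$. In particular, it gives a two-source extractor of degree four with the same parameters. To our knowledge, no explicit two-source extractor of any fixed degree was known to work for all positive entropy rates, while degree two is impossible below rate $1/2$. The construction is a sum of products of two inner products, each product being computed over a finite field of a different size. Finally, the min-entropy is lowered to $n/(\log n)^{c(d-2)}$ using degree $2d$, and the output is extended to almost all of the min-entropy using degree $41$.
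\end{abstract}

\section{Introduction}\label{sec intro}

\IEEEPARstart{R}{andomness} extractors turn imperfect random sources into nearly uniform bits, as required in cryptography and in randomized algorithms. No deterministic function extracts from every source of high min-entropy, so some structure must be assumed. The classical assumption is that two independent sources are available. In this model, the inner product is an extractor when both sources have entropy rate above $1/2$ \cite{chor}, and Bourgain \cite{bourgain} gave the first explicit extractor below that rate.

\textit{Sumset sources}, meaning sums of two independent sources, were later introduced in \cite{chatt-li} as a common generalization of independent and affine sources. Explicit extractors for polylogarithmic min-entropy were obtained in \cite{cz} for two sources and in \cite{chatt-liao} for sumsets, and logarithmic min-entropy was reached in \cite{li23}. These extractors have at best polynomially small error. Very recently, Doron and Goodman \cite{doron} obtained two-source extractors with negligible error for min-entropy $n^{1-\Omega(1)}$, and Li \cite{li26} obtained two-source and sumset extractors with exponentially small error for every constant rate. See also the work of Lewko \cite{lewko}.

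A parallel line of work asks how simple an extractor can be, as measured by its \textit{degree} as a polynomial map. The inner product has degree two, and Bourgain's extractor has a version of degree four over $\F_3$. Random polynomials of fixed degree extract from affine sources \cite{cohen-tal}, local sources \cite{local} and sumset sources \cite{agmr} of sublinear min-entropy. For sumset sources, a random quartic suffices. However, in the explicit constructions that we know of, the degree is not bounded as the entropy rate tends to zero. This is the case for affine sources in \cite{bourgain07,bsk,li11,li-zhong}, and for independent sources in \cite{li26,lewko}. This leaves the following question, whose analogue for local sources is posed in \cite[Sec. 1.2]{local}: \textit{Is there an explicit two-source or sumset extractor for min-entropy $o(n)$ whose degree is an absolute constant?}

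In this work, we answer this question affirmatively, with degree four. We split the input into rows using a linear condenser, we compute a product of two inner products in each row, and we add the results. Only one row is guaranteed to have high entropy, and the difficulty is to prevent the other rows from cancelling it. To this end, the $j$th row is computed in its own field $\F_{2^{a_j}}$, where the extension degrees $a_j$ grow geometrically. The extension degree moves two measures of complexity in opposite directions. A row over a small field depends on few quadratic forms, so it can be set to zero on suitable subspaces. A row over a large field has small rank when its variables are grouped in a different way. Hence, wherever the good row lies, the rows before it can be removed, and the rows after it have too little rank to cancel it.

We obtain the following results:

1) We give an explicit sumset extractor of degree four for min-entropy $n/(\log n)^c$ (Theorem \ref{th main}). It yields two-source extractors and Ramsey graphs defined by a quartic polynomial (Corollary \ref{cor two-source}). The degree is within one of the smallest possible value.

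2) The error is $2^{-\Omega(n^\alpha)}$ for any $\alpha<1/2$. For comparison, the bound in \cite{agmr} for random polynomials of fixed degree gives only polynomially small error on sumset sources.

3) For every constant $A$, degree $O(A+1)$ suffices for min-entropy $n/(\log n)^A$ (Theorem \ref{th higher degree}).

4) Almost all of the min-entropy can be extracted with degree $41$ (Theorem \ref{th long output}).

Several ingredients are due to others. The linear condenser is that of Li and Zhong \cite{li-zhong}. The plan of applying a few bilinear forms to independent sources, and treating the result as a mixture of affine sources, is due to Doron and Goodman \cite{doron}, as is the regularity theorem that justifies it. Rows were separated by geometrically growing parameters in \cite{li11,li26}, at the price of a degree that grows with the number of rows. Bounding ranks after grouping variables is the partial derivative method \cite{nw}. What is new here is the use of two opposite measures, which keeps the degree fixed, and the quartic that realizes them.

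Section \ref{sec prelim} collects the tools that we need. Section \ref{sec construction} describes the construction and states the main theorem. In Section \ref{sec ranks}, we analyze the construction on pairs of subspaces. In Section \ref{sec reduction}, we reduce sumset sources to that case and complete the proof. Section \ref{sec comparisons} compares the parameters with earlier ones, and Section \ref{sec further} gives the extensions in Items 3 and 4. We close in Section \ref{sec conclusion}.

\subsection*{Notation}

Logarithms are in base $2$, and $[n]=\{1,2,\ldots,n\}$. Subspaces, dimensions, ranks and linear maps are over $\F_2$ unless another field is named. We write $\Tr$ for the trace from a finite field of characteristic $2$ to $\F_2$. The \textit{degree} of a map is the largest degree of its coordinates as polynomials over $\F_2$. A map on $\F_2^n$ is \textit{explicit} if it can be evaluated deterministically in time polynomial in $n$. The symbols $C_0,C_1,C_2,C_3$ denote absolute constants, each at least $1$.

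\section{Preliminaries on Sources, Quadratic Maps and Condensers}\label{sec prelim}

In Subsection \ref{subsec sources}, we recall sumset extractors and some standard facts. In Subsection \ref{subsec condensers}, we review linear condensers.

\subsection{Sumset Sources and Quadratic Maps}\label{subsec sources}

The min-entropy of a random variable $X$ is $H_\infty(X)=-\log\max_x\Pr[X=x]$. Two random variables are \textit{$\varepsilon$-close} if their statistical distance is at most $\varepsilon$. The \textit{bias} of a random bit $b$ is $|\E(-1)^b|$.

\begin{definition}[\textbf{Sumset extractors \cite{chatt-li}}]
A map $\Ext:\F_2^n\longrightarrow\F_2^e$ is a $(k,\varepsilon)$ sumset extractor if $\Ext(X+Y)$ is $\varepsilon$-close to uniform for all independent $X,Y$ on $\F_2^n$ with $H_\infty(X),H_\infty(Y)\geq k$.
\end{definition}

\begin{definition}[\textbf{Polar maps}]
For a map $F$ of degree at most $2$, its polar is the bilinear map
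$$\widetilde F(x,y)=F(x+y)+F(x)+F(y)+F(0).$$
For subspaces $V,W$ of its domain, we denote by $F[V,W]$ the span of $\{\widetilde F(x,y)\mid x\in V,\ y\in W\}$.
\end{definition}

Note that, for all $x,y,z$,
\begin{equation}\label{eq second derivative}
F(z+x+y)+F(z+x)+F(z+y)+F(z)=\widetilde F(x,y).
\end{equation}
We use the following standard facts (see, e.g., \cite{vadhan,chor}).
\begin{enumerate}
\item[(F1)] For an integer $k$, a source of min-entropy at least $k$ is a convex combination of uniform distributions on sets of size $2^k$.
\item[(F2)] If $Z$ takes values in an affine space of dimension $r$, and every nonconstant affine function on that space has bias at most $\beta$ under $Z$, then $Z$ is $2^{r/2}\beta$-close to uniform on it.
\item[(F3)] If $X,Y$ are independent on $\F_2^r$, then $X\cdot Y$ has bias at most $2^{(r-H_\infty(X)-H_\infty(Y))/2}$.
\item[(F4)] If $q$ has degree at most $2$ and $\widetilde q$ has rank $r$ on $D\times D$, then $q$ has bias at most $2^{-r/2}$ on each coset of $D$.
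\item[(F5)] Restricting a bilinear form to subspaces of codimensions $c_1$ and $c_2$ lowers its rank by at most $c_1+c_2$.
\end{enumerate}

The next result combines the Balog-Szemer\'edi-Gowers theorem \cite{tao-vu} with the polynomial Freiman-Ruzsa theorem \cite{ggmt}.

\begin{proposition}[\textbf{\cite{tao-vu,ggmt}}]\label{prop pfr}
Let $M\geq1$, and let $A\subseteq\F_2^r$ be a nonempty set containing at least $2^{-M}|A|^3$ solutions of $x_1+x_2=x_3+x_4$. There is a subspace $H$ with $|H|\leq|A|$, one of whose cosets contains at least $2^{-O(M)}|A|$ elements of $A$. The implied constant is absolute.
\end{proposition}

\subsection{Linear Condensers}\label{subsec condensers}

Explicit dimension expanders over $\F_2$ follow from the monotone expanders of Bourgain and Yehudayoff \cite{by} and the reduction of Dvir and Shpilka \cite{ds}.

\begin{proposition}[\textbf{Dimension expanders \cite{by,ds}}]\label{prop expanders}
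There are constants $D$ and $0<\beta\leq1$ such that, for all large $u$, one may compute in polynomial time matrices $T_1,\ldots,T_D\in\F_2^{u\times u}$ with $\dim\sum_iT_iU\geq(1+\beta)\dim U$ for every subspace $U$ of dimension at most $u/2$.
\end{proposition}

The following is the condenser of \cite{li-zhong}, which is stated there for an output rate slightly above $1/2$. We include the proof since we need rate $0.9$.

\begin{proposition}[\textbf{Linear condensers \cite{li-zhong}}]\label{prop condenser}
There is a constant $C_1$ with the following property. Let $n$ be a power of two, let $0<\delta_0\leq1/2$, and assume that $\delta_0^{C_1}n\geq C_1$. One may compute in polynomial time linear maps $E_1,\ldots,E_t:\F_2^n\longrightarrow\F_2^m$, where $m$ is a power of two,
$$t\leq\delta_0^{-C_1}\quad\textrm{and}\quad\delta_0^{C_1}n\leq m\leq\delta_0n,$$
such that every subspace $U$ with $\dim U\geq\delta_0n$ satisfies $\dim E_b(U)\geq0.9m$ for some $b\in[t]$.
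\end{proposition}
\begin{proof}
Add the identity and all transposes to the matrices in Proposition \ref{prop expanders}. Let $u/2<\dim U\leq0.9u$ and $U'=\sum_iT_iU$. Then $\sum_iT_i(U'^\perp)\subseteq U^\perp$, hence $u-\dim U\geq(1+\beta)(u-\dim U')$, and $\dim U'\geq(1+\beta/20)\dim U$. After renaming $D$ and $\beta$, we may thus assume that expansion holds up to dimension $0.9u$. Set $\eta=\beta/(2D+3)$.

Consider the $D+2$ maps that send $(x_1,x_2)\in\F_2^{2u}$ to $x_1$, to $x_2$ and to $x_1+T_ix_2$. Let $V\subseteq\F_2^{2u}$ have dimension $2\theta u>0$. One of the first two images of $V$ has dimension at least $\theta u$. We claim that, if $\theta\leq0.9$, then one of the $D+2$ images has dimension at least $(1+\eta)\theta u$.

Assume not, and let $K_1=\{x\mid(x,0)\in V\}$ and $K_2=\{x\mid(0,x)\in V\}$. Both have dimension larger than $(1-\eta)\theta u$, and each space $K_1+T_iK_2$ has dimension smaller than $(1+\eta)\theta u$. Therefore
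$$\dim\sum_iT_iK_2<(1+(2D+1)\eta)\theta u.$$
For large $u$, the space $K_2$ has a subspace of dimension between $(1-\eta)\theta u$ and $0.9u$. Expansion then gives $(1+\beta)(1-\eta)<1+(2D+1)\eta$, contradicting the choice of $\eta$.

It now suffices to take all compositions of $\lceil\log(1/\delta_0)/\log(1+\eta)\rceil$ such steps.
\end{proof}

\section{Main Construction of Quartic Extractors}\label{sec construction}

In this section, we give the construction and state the main theorem. Its proof takes the next two sections.

\begin{construction}\label{construction 1}
Fix a power of two $n$, an \textit{entropy rate} $0<\delta\leq1/2$ and an \textit{output length} $e$. Let $E_1,\ldots,E_t$ be the maps in Proposition \ref{prop condenser} for $\delta_0=\delta/8$. List all $N=t^4$ quadruples of these maps as $(E_{j,1},E_{j,2},E_{j,3},E_{j,4})$, for $j\in[N]$. We call $j$ a \textit{row}.

Let $a_0$ be the least power of two with $a_0\geq8e$, set $a_j=32^ja_0$, and assume that $a_N\leq m$. The \textit{field of row $j$} is $\LL_j=\F_{2^{a_j}}$. In row $j$, identify $\F_2^m$ linearly with $\LL_j^{m/a_j}$, and let $\langle\cdot,\cdot\rangle_j$ be the standard $\LL_j$-bilinear inner product. Define:
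\begin{enumerate}
\item \textit{Inner map}: $F=(\mu_j,\nu_j)_{j=1}^N:\F_2^n\longrightarrow\prod_{j=1}^N\LL_j^2$, where
$$\mu_j(z)=\langle E_{j,1}z,E_{j,2}z\rangle_j\quad\textrm{and}\quad\nu_j(z)=\langle E_{j,3}z,E_{j,4}z\rangle_j.$$
\item \textit{Outer map}: $G:\prod_{j=1}^N\LL_j^2\longrightarrow\F_2^e$, where
$$G\big((u_j,v_j)_{j=1}^N\big)=\sum_{j=1}^NP_j(u_jv_j),$$
and $P_j:\LL_j\longrightarrow\F_2^e$ takes the first $e$ coordinates in a fixed basis.
\item \textit{Extractor}: $\Ext=G\circ F$.
\end{enumerate}
\end{construction}

Both $F$ and $G$ have degree at most $2$, so $\Ext$ has degree at most $4$. It is explicit, since the fields $\LL_j$ can be constructed deterministically in polynomial time \cite{shoup}. The inner map has
\begin{equation}\label{eq R}
R=2\sum_{j=1}^Na_j\leq4\cdot32^Na_0
\end{equation}
output bits.

Our main result is the following. It is proven in Subsection \ref{subsec proof main}.

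\begin{theorem}\label{th main}
There is an absolute constant $c>0$ such that, for every $0<\alpha<1/2$ and all sufficiently large $n$, there is an explicit $(k,\varepsilon)$ sumset extractor $\Ext:\F_2^n\longrightarrow\F_2^e$ of degree at most $4$, where
$$k=\frac{n}{(\log n)^c},\qquad e=\lfloor n^\alpha\rfloor\qquad\textrm{and}\qquad\varepsilon=2^{-2e}.$$
\end{theorem}

\begin{corollary}\label{cor two-source}
With notation as in Theorem \ref{th main}, let $f$ be the first output bit of $\Ext$. The following hold:
\begin{enumerate}
\item The map $(x,y)\mapsto\Ext(x+y)$ is an explicit two-source extractor of degree at most $4$, for min-entropy $k$ and with error $\varepsilon$.
\item The graph on $\F_2^n$ that joins distinct $x,y$ when $f(x+y)=1$ has no clique or independent set of size $2^{\lceil k\rceil+1}$.
\end{enumerate}
\end{corollary}
\begin{proof}
Item 1 is a restatement. For Item 2, split such a set into two halves $A$ and $B$. Then $f$ is constant on $A+B$, contradicting Theorem \ref{th main}.
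\end{proof}

\begin{remark}
Every polynomial of degree at most $2$ on $\F_2^n$ is constant on an affine subspace of dimension at least $n/2-1$. The uniform distribution on such a subspace is a sumset source. Hence a sumset extractor for min-entropy $o(n)$ has degree at least $3$.
\end{remark}

\section{Ranks on Arbitrary Pairs of Subspaces}\label{sec ranks}

In this section, we show that the outer map of Construction \ref{construction 1} has large rank on $F[V,W]$ for any two large subspaces $V$ and $W$. We treat a single row in Subsection \ref{subsec one row}, and the sum of all rows in Subsection \ref{subsec all rows}.

\subsection{The Crossed Rank of One Row}\label{subsec one row}

\begin{definition}[\textbf{Crossed rank}]
Let $T(x,y,x',y')$ be a $4$-linear form on $U_1\times U_2\times U_3\times U_4$. Its crossed rank $\Rk_\times(T)$ is the rank of the bilinear form on $(U_1\otimes U_3)\times(U_2\otimes U_4)$ given by $(x\otimes x',y\otimes y')\mapsto T(x,y,x',y')$.
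\end{definition}

Crossed rank is subadditive. The next lemma shows that, for one row, it is inversely proportional to the extension degree. It also shows that the first argument need only range over a small subspace.

\begin{lemma}\label{lemma crossed}
Let $\LL=\F_{2^a}$, $m=aw$ and $\kappa\in\LL\setminus\{0\}$. Let $A_r:U_r\longrightarrow\LL^w$ be $\F_2$-linear, for $r=1,2,3,4$, and define
$$T(x,y,x',y')=\Tr\big(\kappa\langle A_1x,A_2y\rangle\langle A_3x',A_4y'\rangle\big).$$
The following hold:
\begin{enumerate}
\item $\Rk_\times(T)\leq m^2/a$.
\item If $A_1(U_1)$ and $A_2(U_2)$ contain $h_1$ and $h_2$ vectors, respectively, that are linearly independent over $\LL$, then
$$\Rk_\times(T)\geq h_1\dim A_3(U_3)+h_2\dim A_4(U_4)-m^2/a.$$
\end{enumerate}
\end{lemma}
\begin{proof}
For $u,v\in\LL^w$, write $u^Tv\in\LL^{w\times w}$ for their outer product. With the entrywise inner product on matrices,
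$$T(x,y,x',y')=\Tr\big(\kappa\langle(A_1x)^T(A_3x'),(A_2y)^T(A_4y')\rangle\big).$$
The form $\Tr(\kappa\langle\cdot,\cdot\rangle)$ is nondegenerate on $\LL^{w\times w}$, which has dimension $aw^2=m^2/a$ over $\F_2$. Thus $\Rk_\times(T)$ is the rank of this form on $D_1\times D_2$, where $D_1$ and $D_2$ are the $\F_2$-spans of the matrices $(A_1x)^T(A_3x')$ and $(A_2y)^T(A_4y')$, respectively. Item 1 follows.

If $u_1,\ldots,u_{h_1}\in A_1(U_1)$ are independent over $\LL$, then the sum of the spaces $u_s^TA_3(U_3)\subseteq D_1$ is direct. Hence $\dim D_1\geq h_1\dim A_3(U_3)$, and similarly for $D_2$. Item 2 follows from (F5).
\end{proof}

\subsection{Rows over Different Fields Do Not Cancel}\label{subsec all rows}

\begin{theorem}\label{th rank}
With notation as in Construction \ref{construction 1}, let $V,W\subseteq\F_2^n$ be subspaces of dimension at least $\delta n/2$. Let $\lambda\in\F_2^e$ be nonzero, and set $Q=\lambda\cdot G$. Then $\widetilde Q$ has rank larger than $a_0$ on $F[V,W]\times F[V,W]$.
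\end{theorem}
\begin{proof}
Since each $P_j$ is onto, we have $Q((u_j,v_j)_j)=\sum_j\Tr(\kappa_ju_jv_j)$ with $\kappa_j\in\LL_j\setminus\{0\}$. Define
$$T(x,y,x',y')=\widetilde Q\big(\widetilde F(x,y),\widetilde F(x',y')\big).$$
Then $T=\sum_jT_j$, where
\begin{equation}\label{eq Tj}
T_j(x,y,x',y')=\Tr\Big(\kappa_j\big(\widetilde\mu_j(x,y)\widetilde\nu_j(x',y')+\widetilde\nu_j(x,y)\widetilde\mu_j(x',y')\big)\Big).
\end{equation}
Here $\widetilde\mu_j(x,y)=\langle E_{j,1}x,E_{j,2}y\rangle_j+\langle E_{j,2}x,E_{j,1}y\rangle_j$, and similarly for $\widetilde\nu_j$. Assume that the rank in the statement is at most $a_0$. We reach a contradiction in three steps.

\textit{1) Choosing a good row.} We choose maps $A_1,A_2,A_3,A_4\in\{E_1,\ldots,E_t\}$ in this order, so that $\dim A_r(U_r)\geq0.9m$, where
\begin{align*}
U_1&=V, & U_2&=W\cap\ker A_1,\\
U_3&=V\cap\ker A_1\cap\ker A_2, & U_4&=W\cap\ker A_1\cap\ker A_2\cap\ker A_3.
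\end{align*}
This is possible by Proposition \ref{prop condenser}, because $\dim U_r\geq\delta n/2-3m\geq\delta n/8$. Let $i$ be the row with quadruple $(A_1,A_2,A_3,A_4)$, and write $a=a_i$ and $w=m/a$.

On $U_1\times U_2\times U_3\times U_4$, we have $A_1y=A_1x'=A_1y'=0$ and $A_3y'=0$. Hence $\widetilde\mu_i(x',y')=0$, and (\ref{eq Tj}) becomes
\begin{equation}\label{eq Ti}
T_i(x,y,x',y')=\Tr\big(\kappa_i\langle A_1x,A_2y\rangle_i\langle A_3x',A_4y'\rangle_i\big).
\end{equation}

\textit{2) Removing the rows over smaller fields.} By assumption, the radical of $\widetilde Q$ in $F[V,W]$ is cut out by at most $a_0$ linear functions. Compose them with $\widetilde F$ to obtain bilinear forms on $V\times W$. Let $\mathcal B$ consist of these forms, together with the $\F_2$-coordinates of $\widetilde\mu_j$ and $\widetilde\nu_j$ for all $j<i$. Then
$$|\mathcal B|\leq a_0+2\sum_{1\leq j<i}a_j\leq\frac{2a}{31}\leq\frac{a}{10}.$$
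If all forms in $\mathcal B$ vanish at $(x,y)\in V\times W$, then $T$ and all $T_j$ with $j<i$ vanish at $(x,y,x',y')$, for every $(x',y')\in V\times W$.

A subspace of $\LL_i^w$ of $\F_2$-dimension at least $\theta m$ contains at least $\theta w$ vectors that are independent over $\LL_i$. We may therefore choose $x_1,\ldots,x_h\in U_1$, with $0.9w\leq h\leq w$, whose images under $A_1$ are independent over $\LL_i$. Let $U_1'$ be their $\F_2$-span, and let
$$U_2'=\{y\in U_2\mid B(x_s,y)=0\textrm{ for all }B\in\mathcal B\textrm{ and all }s\in[h]\}.$$
The codimension of $U_2'$ in $U_2$ is at most $w|\mathcal B|\leq m/10$. Thus $\dim A_2(U_2')\geq0.8m$, and $A_2(U_2')$ contains at least $0.8w$ vectors that are independent over $\LL_i$. On $U_1'\times U_2'\times U_3\times U_4$, it now holds that
\begin{equation}\label{eq cancel}
T_i=\sum_{j>i}T_j.
\end{equation}

\textit{3) Comparing with the rows over larger fields.} We compute crossed ranks on $U_1'\times U_2'\times U_3\times U_4$. By (\ref{eq Ti}) and Item 2 of Lemma \ref{lemma crossed},
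$$\Rk_\times(T_i)\geq(0.9w)(0.9m)+(0.8w)(0.9m)-\frac{m^2}{a}=0.53\,\frac{m^2}{a}.$$
On the other hand, expanding (\ref{eq Tj}) writes $T_j$ as a sum of eight forms of the type in Lemma \ref{lemma crossed}, over the field $\LL_j$. By Item 1 of that lemma,
$$\Rk_\times\Big(\sum_{j>i}T_j\Big)\leq\sum_{j>i}\frac{8m^2}{a_j}\leq\frac{8}{31}\cdot\frac{m^2}{a}.$$
Since $8/31<0.53$, this contradicts (\ref{eq cancel}).
\end{proof}

\section{From Sumset Sources to Affine Sources}\label{sec reduction}

In this section, we show that a quadratic map with few output bits sends a sumset source close to a mixture of affine sources. This is a version of the multi-regularity theorem of Doron and Goodman \cite[Th. 1.4]{doron}, which extends the approximate duality of Ben-Sasson and Ron-Zewi \cite{bsrz}. The method of proof, that spread sources mix quickly, is also from \cite{doron}, and we claim no novelty for it. We give a short complete proof of the form that we need, which applies to sumsets and keeps track of subspaces.

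\subsection{Spread Sources}

\begin{definition}[\textbf{Spread sources}]
A random variable $X$ on a vector space $V$ is $(\gamma,b)$-spread if $H_\infty(\pi X)\geq\gamma\dim\pi(V)-b$ for every linear map $\pi$ on $V$. A nonempty set $A\subseteq x_0+V$ is $\gamma$-spread in $V$ if the uniform distribution on $A+x_0$ is $(\gamma,0)$-spread.
\end{definition}

We first pass from sets to distributions in Proposition \ref{prop pfr}. Norms and convolutions use counting measure.

\begin{lemma}\label{lemma weighted}
There is a constant $C_0$ such that the following holds. Let $p$ be a distribution on $\F_2^r$, let $h\in\mathbb R$ and $M\geq1$, and assume that $\|p\|_\infty\leq2^{-h}$ and $\|p*p\|_2^2\geq2^{-h-M}$. Then there is a subspace $H$ with $\dim H\leq h+C_0M$, one of whose cosets has probability at least $2^{-C_0M}$.
\end{lemma}
\begin{proof}
Let $A=\{x\mid p(x)\geq2^{-h-M-4}\}$, so that $|A|\leq2^{h+M+4}$. Write $p=p_1+p_2$, where $p_1=p1_A$. Then $\|p_2\|_2^2\leq2^{-h-M-4}$. Young's inequality gives $\|p_1*p_1\|_2\geq\|p*p\|_2-2\|p_2\|_2$, hence $\|p_1*p_1\|_2^2\geq2^{-h-M-2}$.

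Since $p_1\leq2^{-h}1_A$, the set $A$ contains at least $2^{3h-M-2}\geq2^{-4M-14}|A|^3$ solutions of $x_1+x_2=x_3+x_4$. It contains at most $|A|^3$ of them, so $|A|\geq2^{h-M}$. Proposition \ref{prop pfr} gives a subspace $H$ with $|H|\leq|A|$ and a coset containing at least $2^{h-O(M)}$ points of $A$. Each of these points has probability at least $2^{-h-M-4}$.
\end{proof}

We denote by $X^{(s)}$ the sum of $s$ independent copies of $X$.

\begin{lemma}[\textbf{Growth}]\label{lemma growth}
Let $0<\gamma\leq1$ and $b\geq0$. If $X$ is $(\gamma,b)$-spread, then $X^{(4)}$ is $(\gamma',2b+1)$-spread, where $\gamma'=\gamma+\gamma(1-\gamma)/(2C_0)$.
\end{lemma}
\begin{proof}
Let $\pi$ have rank $r$, and let $p$ be the distribution of $\pi X$ on $\pi(V)$. Set $h=\gamma r-b$, $h'=H_\infty(\pi X^{(4)})\geq h$ and $M=\max\{1,h'-h\}$. By Cauchy-Schwarz,
$$\|p*p\|_2^2\geq\|p*p*p*p\|_\infty=2^{-h'}\geq2^{-h-M}.$$
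Let $H$ be as in Lemma \ref{lemma weighted}. Applying spreadness to $\pi$ followed by the quotient by $H$, we obtain
$$C_0M\geq\gamma(r-h-C_0M)-b.$$
Thus $2C_0M\geq\gamma(1-\gamma)r-b$, and $h'\geq h+M-1\geq\gamma'r-2b-1$.
\end{proof}

\begin{lemma}\label{lemma bias}
There is a constant $C_2$ such that, for each $0<\gamma\leq1/2$, some integer $s\leq\gamma^{-C_2}$ has the following property. Let $A$ and $B$ be $\gamma$-spread in $V$ and $W$, respectively. Let $q$ have degree at most $2$, and let $\widetilde q$ have rank $\rho$ on $V\times W$. Then $q(x+y)$ has bias at most $2^{1-\rho/(4s^2)}$ for uniform $(x,y)\in A\times B$.
\end{lemma}
\begin{proof}
Translate $A$ and $B$ into $V$ and $W$, and let $X$ and $Y$ be independent and uniform on the translates. Apply Lemma \ref{lemma growth} repeatedly. After $j=O(\log(1/\gamma))$ steps, with $s=4^j$, both $X^{(s)}$ and $Y^{(s)}$ are $(3/4,s)$-spread.

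By (\ref{eq second derivative}), we must bound the bias $\beta$ of $\varphi(X)+\psi(Y)+\widetilde q(X,Y)$, for certain functions $\varphi$ and $\psi$. Following \cite{bourgain}, we apply H\"older's inequality twice, using that $s$ is even. First,
$$\beta^s\leq\E_Y\Big(\E_X(-1)^{\varphi(X)+\widetilde q(X,Y)}\Big)^s\leq\E_{X^{(s)}}\Big|\E_Y(-1)^{\widetilde q(X^{(s)},Y)}\Big|,$$
and then $\beta^{s^2}\leq\E(-1)^{\widetilde q(X^{(s)},Y^{(s)})}$.

Write $\widetilde q(x,y)=\pi x\cdot\pi'y$, where $\pi:V\longrightarrow\F_2^\rho$ and $\pi':W\longrightarrow\F_2^\rho$ are onto. Both $\pi X^{(s)}$ and $\pi'Y^{(s)}$ have min-entropy at least $3\rho/4-s$. Hence (F3) gives $\beta^{s^2}\leq2^{s-\rho/4}$, and the result follows.
\end{proof}

\subsection{Partitions into Spread Rectangles}

Fix $\gamma>0$. For a nonempty set $A$ contained in a coset of $V$, define
$$\Phi(A,V)=\log|A|-\gamma\dim V.$$

\begin{lemma}\label{lemma partition}
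Let $A$ be a nonempty subset of a coset of $V$. Let $V_0\subseteq V$ have codimension at most $\rho$, let $\varphi:A\longrightarrow\F_2$, and let $0<\eta<1$. All but an $\eta$ fraction of $A$ can be partitioned into sets $A'$, each with a subspace $V'\subseteq V_0$, such that $\varphi$ is constant on $A'$, the set $A'$ is $\gamma$-spread in $V'$, and
$$\Phi(A',V')\geq\Phi(A,V)-\rho-1-\log(1/\eta).$$
\end{lemma}
\begin{proof}
Suppose that the set $A^*$ of points not yet covered has size at least $\eta|A|$. Among the nonempty sets
$$A'=A^*\cap(x+V')\cap\varphi^{-1}(b),$$
with $V'\subseteq V_0$ and $b\in\F_2$, remove one that maximizes $\Phi(A',V')$. The choice $V'=V_0$, with the most popular coset and value, gives the stated bound. By maximality, a coset of a subspace of codimension $r$ in $V'$ contains at most $2^{-\gamma r}|A'|$ points of $A'$. Hence $A'$ is $\gamma$-spread in $V'$. Repeat until fewer than $\eta|A|$ points remain.
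\end{proof}

\begin{theorem}\label{th reduction}
There is a constant $C_3$ such that the following holds. Let $F:\F_2^n\longrightarrow\F_2^R$ have degree at most $2$, let $0<\delta\leq1/2$, and assume that $n\geq\delta^{-C_3}R^2$. Let $X,Y$ be independent with min-entropy at least $\delta n$. Then $F(X+Y)$ is $2^{-R}$-close to a convex combination of uniform distributions on affine subspaces. The direction space of each of these contains $F[V,W]$, for some subspaces $V,W$ of dimension at least $\delta n/2$.
\end{theorem}
\begin{proof}
By (F1), we may assume that $X$ and $Y$ are uniform on sets of size $2^{\lfloor\delta n\rfloor}$. Set $\gamma=\delta/4$, take $s$ from Lemma \ref{lemma bias}, and set $\rho=8s^2(R+1)$ and $\eta=2^{-2R-2}$.

A \textit{cell} is a tuple $(A,V,B,W)$, where $A$ is $\gamma$-spread in $V$ and $B$ is $\gamma$-spread in $W$. For a cell, let $\Lambda$ be the space of all $\lambda\in\F_2^R$ such that $\lambda\cdot F$ is constant on $A+B$ and $\lambda\cdot\widetilde F$ vanishes on $V\times W$. The cell is \textit{regular} if $\lambda\cdot\widetilde F$ has rank larger than $\rho$ on $V\times W$ for all $\lambda\notin\Lambda$.

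We first apply Lemma \ref{lemma partition} to both supports, with $V_0=V=\F_2^n$ and $\varphi=0$, and obtain an initial family of cells. A cell that is not regular is then refined as follows. Choose $\lambda\notin\Lambda$ such that the polar of $q=\lambda\cdot F$ has rank at most $\rho$ on $V\times W$, and fix $y_0\in B$. Apply Lemma \ref{lemma partition} to $A$, with
$$V_0=\{x\in V\mid\widetilde q(x,y)=0\textrm{ for all }y\in W\}\quad\textrm{and}\quad\varphi(x)=q(x+y_0).$$
For $x,x'$ in the same part $A'$ and $y\in B$, equation (\ref{eq second derivative}) gives
$$q(x+y)+q(x'+y)=\varphi(x)+\varphi(x')+\widetilde q(x+x',y+y_0)=0.$$
Thus $q(x+y)$ is a function of $y$ alone on $A'\times B$. For each part $A'$, apply Lemma \ref{lemma partition} to $B$, with this function and with the whole space $W$ in place of $V_0$. In each resulting cell, the new space $\Lambda$ contains both the old one and $\lambda$.

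Consequently, after at most $R+1$ rounds, including the initial one, all cells are regular. The total probability discarded is at most $2(R+1)\eta\leq2^{-R-1}$. Each round lowers $\Phi$ on each side by at most $\rho+2R+3\leq2\rho$. So, in every final cell,
$$\dim V\geq\Phi(A,V)\geq\frac{3\delta n}{4}-1-2(R+1)\rho\geq\frac{\delta n}{2},$$
provided that $C_3$ is large enough. The same holds for $W$.

Finally, condition on a final cell. Then $F(X+Y)$ lies in a coset of $\Lambda^\perp$, and $\Lambda^\perp\supseteq F[V,W]$. By Lemma \ref{lemma bias}, $\lambda\cdot F(X+Y)$ has bias at most $2^{-2R-1}$ for every $\lambda\notin\Lambda$. By (F2), $F(X+Y)$ is $2^{-R-1}$-close to uniform on that coset.
\end{proof}

\subsection{Proof of the Main Theorem}\label{subsec proof main}

\begin{proof}[Proof of Theorem \ref{th main}]
Set $c=1/(10C_1)$ and $\delta=(\log n)^{-c}/2$. Append zeros to the input so that its length becomes a power of two, less than $2n$. The sources then have entropy rate at least $\delta$, and we apply Construction \ref{construction 1} with this rate.

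By Proposition \ref{prop condenser}, $N\leq(8/\delta)^{4C_1}=O((\log n)^{0.4})$ and $m=n^{1-o(1)}$. Thus $32^N=n^{o(1)}$, and $R=n^{\alpha+o(1)}$ by (\ref{eq R}). Since $\alpha<1/2$, both $a_N\leq m$ and the hypothesis of Theorem \ref{th reduction} hold for large $n$.

Let $Z$ be uniform on one of the affine subspaces in Theorem \ref{th reduction}, and let $\lambda\in\F_2^e$ be nonzero. The direction space contains some $F[V,W]$ as in Theorem \ref{th rank}, so the polar of $\lambda\cdot G$ has rank larger than $a_0\geq8e$ on it. By (F4), $\lambda\cdot G(Z)$ has bias at most $2^{-4e}$. By (F2), $G(Z)$ is $2^{-3e}$-close to uniform. The total error is at most $2^{-R}+2^{-3e}\leq2^{-2e}$.
\end{proof}

\section{Comparison with Other Extractors from the Literature}\label{sec comparisons}

In this section, we compare Construction \ref{construction 1} with earlier extractors. Table \ref{table comparison} lists their parameters. A dash means that we know of no constant bound on the degree.

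\begin{table}[!t]
\caption{Two-source and sumset extractors for $n$-bit sources}
\label{table comparison}
\centering
\begin{tabular}{c||c|c|c|c|c}
\hline
Extractor & Sources & Min-entropy & Degree & Error & Explicit\\
\hline\hline
Construction \ref{construction 1} & Sumset & $n/(\log n)^c$ & $4$ & $2^{-\Omega(n^\alpha)}$, any $\alpha<1/2$ & Yes\\
\hline
Chor-Goldreich \cite{chor} & Two & $(1/2+\delta)n$ & $2$ & $2^{-\Omega(n)}$ & Yes\\
\hline
Bourgain \cite{bourgain} & Two & $(1/2-\Omega(1))n$ & $4$, over $\F_3$ & $2^{-\Omega(n)}$ & Yes\\
\hline
Li \cite{li26} & Sumset & $\delta n$ & Grows with $1/\delta$ & $2^{-\Omega(n)}$ & Yes\\
\hline
Doron-Goodman \cite{doron} & Two & $n^{1-\Omega(1)}$ & -- & $2^{-n^{\Omega(1)}}$ & Yes\\
\hline
Li \cite{li23} & Sumset & $O(\log n)$ & -- & Constant & Yes\\
\hline
Alrabiah \textit{et al.} \cite{agmr} & Sumset & $O(\sqrt n/\varepsilon)$ & $4$ & $\varepsilon$ & No\\
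\hline
\end{tabular}
\end{table}

The closest explicit constructions are \cite{li26} and \cite{doron}. In \cite{li26}, the rows are merged by an elementary symmetric polynomial whose degree is about half the number of rows, and that number grows with $1/\delta$. In Construction \ref{construction 1}, the rows are simply added, and their number only affects the field sizes. The construction in \cite{doron} also begins with a bilinear map, but no constant bound on its total degree is known to us.

When the degree is not a concern, these works have better parameters than ours: \cite{doron,li23} need less min-entropy, and \cite{li26} has smaller error at constant rates. Some loss is unavoidable, since degree $d$ requires min-entropy $\Omega(n^{1/(d-1)})$ \cite{cohen-tal}. Still, our min-entropy is far above that of random quartics, and the constant $c$, which comes from \cite{by}, is small. It is shown in \cite{agmr} that there also exist quartic two-source extractors with low error for any linear min-entropy, but that result is not explicit.

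\section{Further Improvements at Higher Fixed Degree: Lower Entropy and Longer Outputs}\label{sec further}

In this section, we give two extensions in which the degree is larger, but still independent of $n$.

\subsection{Lower Entropy}

Construction \ref{construction 1} can hold only $O(\log n)$ rows, since their sizes form a geometric sequence. We now give each row several sizes, chosen so that no row dominates another.

\begin{lemma}\label{lemma antichain}
Let $d\geq3$, $N\geq2$, $e\geq1$ and $J=\lceil N^{1/(d-2)}\rceil$. There are spaces $S_1,\ldots,S_N$, each of dimension at most $2e(2dN)^{d^3J}$, and a map $G:\prod_jS_j\longrightarrow\F_2^e$ of degree at most $d$, computable in time polynomial in its input length, with the following property. If $Z$ is uniform on a coset of a subspace $D$ that projects onto some $S_i$, then $G(Z)$ is $2^{-3e}$-close to uniform.
\end{lemma}
\begin{proof}
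Let $p=d-1$, $\Gamma=2dN$ and $\KK=\F_{2^e}$, which we identify with $\F_2^e$. Assign to the rows $j\in[N]$ distinct vectors $(\ell_1(j),\ldots,\ell_{p-1}(j))\in\{0,\ldots,J-1\}^{p-1}$, and set
$$\ell_p(j)=(p-1)(J-1)-\sum_{s<p}\ell_s(j).$$
Then $0\leq\ell_s(j)<dJ$. All rows have the same sum $\sum_s\ell_s(j)$, so for $j\neq i$ there is an $s$ with $\ell_s(j)<\ell_s(i)$.

Set $a_{j,s}=\Gamma^{sdJ+\ell_s(j)}$. An element of $S_j$ consists of vectors $u_{j,s}\in\KK^{a_{j,s}}$, for $s\in[p]$, and a $\KK$-multilinear form $M_j$ on $\prod_s\KK^{a_{j,s}}$. The bound on $\dim S_j$ follows. Define
$$G=\sum_{j=1}^NM_j(u_{j,1},\ldots,u_{j,p}).$$

Fix $\kappa\in\KK\setminus\{0\}$, and let $\beta$ be the bias of $\Tr(\kappa G(Z))$. Applying Cauchy-Schwarz $d$ times gives $\beta^{2^d}\leq\E(-1)^{T(z_1,\ldots,z_d)}$, where the $z_r\in D$ are independent and uniform, and
$$T(z_1,\ldots,z_d)=\sum_j\sum_\sigma\Tr\Big(\kappa M_j(z_{\sigma(d)})\big(u_{j,1}(z_{\sigma(1)}),\ldots,u_{j,p}(z_{\sigma(p)})\big)\Big).$$
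Here $\sigma$ runs over the permutations of $[d]$. This expectation is the probability that $T$ vanishes identically in one argument when the others are random. Hence it can only increase when the arguments are restricted to subspaces \cite{lovett}.

For $s\in[p]$, let $D_s\subseteq D$ be the subspace on which $u_{j,s'}=0$ for all $j$ and all $s'<s$, and $u_{j,s}=0$ for all $j$ with $\ell_s(j)<\ell_s(i)$. At most $pN$ vectors are set to zero, each of length at most $a_{i,s}/\Gamma$. So $D_s$ has codimension at most $ea_{i,s}/2$ in $D$. Restrict $z_s$ to $D_s$ for $s\leq p$, and $z_d$ to $D_p$.

A term of $T$ can now be nonzero only if $\sigma(s)\leq s$ for all $s<p$, that is, if $\sigma$ fixes $1,\ldots,p-1$. In that case $z_{\sigma(s)}\in D_s$ for all $s\leq p$, so the terms with $j\neq i$ vanish. Write $v_s=u_{i,s}(z_s)$ for $s<p$, and $w(z)=M_i(z)(v_1,\ldots,v_{p-1},\cdot)\in\KK^{a_{i,p}}$. What remains is
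$$T=\Tr\Big(\kappa\big(\langle w(z_d),u_{i,p}(z_p)\rangle+\langle w(z_p),u_{i,p}(z_d)\rangle\big)\Big).$$

Since $D$ projects onto $S_i$, each $v_s$ is zero with probability at most $2^{-ea_{i,s}/2}$. If all $v_s$ are nonzero, then $z\mapsto(w(z),u_{i,p}(z))$ maps $D$ onto $\KK^{2a_{i,p}}$. The bilinear form above then has rank $2ea_{i,p}$ on $D\times D$, and rank at least $ea_{i,p}$ on $D_p\times D_p$ by (F5). Its bias there is at most $2^{-ea_{i,p}}$.

As $a_{i,s}\geq8^d\geq2^{d+6}$, we obtain $\beta^{2^d}\leq d\,2^{-2^{d+5}e}$. Thus $\beta\leq2^{-4e}$, and (F2) completes the proof.
\end{proof}

\begin{theorem}\label{th higher degree}
Let $c$ be as in Theorem \ref{th main}, and fix $d\geq3$ and $0<\alpha<1/2$. For all large $n$, there is an explicit sumset extractor of degree at most $2d$ for min-entropy $n/(\log n)^{c(d-2)}$, with $e=\lfloor n^\alpha\rfloor$ output bits and error $2^{-2e}$.
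\end{theorem}
\begin{proof}
Pad the input as before, set $\delta=(\log n)^{-c(d-2)}/2$, and apply Proposition \ref{prop condenser} with $\delta_0=\delta/8$. List the $N=t^2$ pairs of its maps as $(E_{j,1},E_{j,2})$. In Lemma \ref{lemma antichain}, we then have $J=O((\log n)^{0.2})$, so $R=\sum_j\dim S_j=n^{\alpha+o(1)}\leq m$. Identify $\F_2^m$ with $\F_{2^m}$, fix linear surjections $P_j:\F_{2^m}\longrightarrow S_j$, and define
$$F(z)=\big(P_j((E_{j,1}z)(E_{j,2}z))\big)_{j=1}^N.$$

Let $V,W$ have dimension at least $\delta n/2$. As in Step 1 of Theorem \ref{th rank}, there is a row $i$ such that $E_{i,1}(V)$ and $E_{i,2}(W')$ have dimension at least $0.9m$, where $W'=W\cap\ker E_{i,1}$. On $V\times W'$, any nonzero linear function of the $i$th component of $\widetilde F(x,y)$ has the form $\Tr(\kappa(E_{i,1}x)(E_{i,2}y))$ with $\kappa\neq0$. It is not identically zero, by (F5). Hence $F[V,W]$ projects onto $S_i$. By Theorem \ref{th reduction} and Lemma \ref{lemma antichain}, $G\circ F$ has error at most $2^{-R}+2^{-3e}\leq2^{-2e}$.
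\end{proof}

\subsection{Longer Outputs}

Following Shaltiel \cite{shaltiel}, we use the output of Theorem \ref{th main} as the seed of a linear extractor. Recall that $C(x,y)$ is a \textit{strong $(k,\varepsilon)$ extractor} if $(Y,C(X,Y))$ is $\varepsilon$-close to uniform whenever $H_\infty(X)\geq k$ and the seed $Y$ is uniform and independent of $X$. We need Trevisan's extractor \cite{trevisan} with the designs of \cite{rrv}, in the form given in \cite{dpvr}.

\begin{proposition}[\textbf{\cite{trevisan,rrv,dpvr}}]\label{prop trevisan}
For $\ell\geq1$ and $r\geq2$, one may compute in time polynomial in $\ell$ and $r$ sets $I_1,\ldots,I_r\subseteq[\tau]$ of size $\ell$, where $\tau=O(\ell^2\log r)$, with the following property. If $C:\F_2^n\times\F_2^\ell\longrightarrow\F_2$ is a strong $(k_1,\varepsilon_1)$ extractor, then $(x,y)\mapsto(C(x,y_{I_1}),\ldots,C(x,y_{I_r}))$ is a strong $(k_1+r+\log(1/\varepsilon_1),3r\sqrt{\varepsilon_1})$ extractor.
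\end{proposition}

\begin{theorem}\label{th long output}
Let $k_0=\lceil n/(\log n)^c\rceil$, with $c$ as in Theorem \ref{th main}. For all large $n$ and every integer $k$ with $3k_0\leq k\leq n$, there is an explicit sumset extractor of degree at most $41$ for min-entropy $k$, with $k-2k_0$ output bits and error $2^{-\Omega(n^{1/10})}$.
\end{theorem}
\begin{proof}
Let $w=\lceil n^{1/10}\rceil$, and index the bits of $x$, padded with zeros, by $[w]^{10}$. For $y=(y_1,\ldots,y_{10})\in(\F_{2^w}^w)^{10}$, define
$$C(x,y)=\Tr\Big(\sum_{i_1,\ldots,i_{10}}x_{i_1,\ldots,i_{10}}\,y_{1,i_1}\cdots y_{10,i_{10}}\Big).$$
This is linear in $x$, and has degree at most $10$ in the $\ell=10w^2$ bits of $y$. For $x\neq0$, its bias over $y$ is the probability that it vanishes identically in $y_{10}$, which is at most $9\cdot2^{-w}$ by the Schwartz-Zippel lemma. Hence $\E_y(\E_X(-1)^{C(X,y)})^2\leq10\cdot2^{-w}$ if $H_\infty(X)\geq w$, and $C$ is a strong $(w,2^{1-w/2})$ extractor.

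Proposition \ref{prop trevisan}, with $r=k-2k_0$, now gives a strong $(k,2^{-\Omega(w)})$ extractor $(x,y)\mapsto L_y(x)$. It is linear in $x$, has degree at most $10$ in $y$, and has seed length $\tau=O(n^{2/5}\log n)$. Take $\alpha=0.45$ in Theorem \ref{th main}, so that $\tau\leq e$, and let $S(z)$ be the first $\tau$ bits of $\Ext(z)$. Our extractor is $z\mapsto L_{S(z)}(z)$, which has degree at most $41$.

Let $Z=X+Y$, where $X,Y$ are independent with min-entropy at least $k$. Fix $y$ and condition on $L_y(X)$ and $L_y(Y)$. The two sources remain independent. Except with probability $2^{1-k_0}$, both still have min-entropy at least $k_0$, and then $S(Z)$ is $2^{-2e}$-close to uniform. Therefore
$$\sum_v\Big|\Pr[S(Z)=y,\ L_y(Z)=v]-2^{-\tau}\Pr[L_y(Z)=v]\Big|\leq2^{-2e}+2^{1-k_0}.$$
Summing over $y$ shows that $L_{S(Z)}(Z)$ is $2^{1-e}$-close to $L_U(Z)$, where $U$ is an independent uniform seed. The latter is $2^{-\Omega(w)}$-close to uniform, since $H_\infty(Z)\geq k$.
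\end{proof}

\section{Conclusion}\label{sec conclusion}

We have given an explicit sumset extractor, and hence a two-source extractor, of degree four for sublinear min-entropy and with negligible error. The rows of a linear condenser are merged by plain addition. They cannot cancel because their fields have very different sizes. Larger fixed degrees allow any polylogarithmic saving in min-entropy, as well as outputs of almost optimal length.

Three questions remain open. The first is whether degree three suffices for min-entropy $o(n)$. The second is whether a fixed degree suffices, explicitly, for min-entropy $n^{1-\Omega(1)}$; the geometric growth of the row sizes limits our method to polylogarithmically many rows. The third is whether the error can be made exponentially small at a fixed degree.

\end{document}
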